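# Maximum Flow and Minimum-Cost Flow With Nearly Linear Communication

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to logarithmic factors, the communication complexity of exact network flow when the arcs of an $n$-vertex graph are divided among several agents. For two agents, the best protocols known to us exchange $\tilde O(n^{3/2})$ bits, against a lower bound of $\Omega(n)$. We give a zero-error protocol for minimum-cost flow, and hence for maximum flow and minimum cut, that uses $O(kn\log^3N)$ bits in expectation. Here $k$ is the number of agents, and $N$ bounds the size of the instance and its integer data. The protocol applies differential quantization to the dual objective. The agents share an affine prediction of this function and encode only the prediction error, a single term at a time. The resulting quantizer obeys a biased compression rule and adapts its length to its input. A geometrically shrinking bias then gives linear convergence at $O(kn\log^2N)$ bits per iteration. The same bound holds, with bounded error, for minimum $s$–$t$ cuts in directed hypergraphs of any rank.

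## I. Introduction

We consider $k\ge2$ agents that jointly hold a directed graph on the public vertex set $[n]$. Each arc $e$ is known to one agent and has an integer capacity $c_e\ge1$ and an integer cost $w_e$. Parallel arcs are allowed. The agents want to solve the minimum-cost circulation problem

$$
\min_f\ w(f)=\sum_e w_ef_e\quad\text{s.t.}\quad \operatorname{div}f=0,\quad 0\le f_e\le c_e, \tag{P}
$$

where $\operatorname{div}f$ is the vector of net outflows. A public integer $N$ bounds $n$, $k$, the number of arcs, and every $c_e$ and $|w_e|$.

Each agent has a two-way channel to a coordinator that has no input, and every bit on every channel is counted. Local computation and private randomness are free. For $k=2$ this is Yao's two-party model [2], up to a constant factor. An optimal flow may use $\Omega(n^2)$ arcs, so each agent is asked to output the flow on its own arcs only.

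Blikstad et al. [3] showed that bipartite matching and uncapacitated flow need only $\tilde O(n)$ bits, leaving open the case of arc capacities. Their cutting-plane method relies on the fact that an uncapacitated arc is a valid dual constraint. An arc of small capacity gives no such constraint, and a subgradient of the dual objective has $n$ coordinates. Later protocols reduced the cost from $\tilde O(n^2)$ to $\tilde O(n^{3/2})$ [7], [8]. To our knowledge, a nearly linear bound has remained open even for minimum $s$–$t$ cut in simple undirected graphs.

We prove such a bound for (P). Our starting point is the quantization scheme of Michelusi, Scutari, and Lee [1] for linearly convergent distributed algorithms. They encode prediction errors, tolerate a distortion of the form "bias plus a fraction of the input", shrink the bias geometrically, and let the code length depend on the input. We apply these principles to the dual objective of (P).

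### A. Summary of main contributions

• **A compression rule for cut functions.** We formulate a model that contains the dual of (P) and hypergraph cut functions. Any routine obeying a suitable *biased compression* (BC) rule minimizes the model exactly, with probability $3/4$, in $O(\log N)$ iterations (Theorem 4).

• **A quantizer that sends one term per round.** We implement the rule with messages that name at most four vertices each. The number of messages adapts to the ratio of the prediction error to the bias (Theorem 5 and Lemma 6).

• **Communication complexity.** Problem (P) is solved with zero error using
$$O(kn\log^3N)\quad\text{bits in expectation}$$
(Theorem 8). This is optimal up to polylogarithmic factors (Corollary 11). Table I compares it with earlier bounds.

| Protocol | Problem | Bits |
|---|---|---|
| [3] | bipartite matching, uncapacitated flow | $\tilde O(n)$ |
| [4], [5] | minimum $s$–$t$ cut, simple undirected graphs | $\tilde O(n^{5/3})$ |
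| [6] | minimum $s$–$t$ cut, simple undirected graphs | $\tilde O(n^{11/7})$ |
| [7], [8] | minimum-cost flow | $\tilde O(n^{3/2})$ |
| **This work** | minimum-cost flow, hypergraph $s$–$t$ cut | $O(n\log^3n)$ |
| Lower bound, from [18] | value of a maximum flow | $\Omega(n)$ |

*Table I. Bounds for two agents and $N=\mathrm{poly}(n)$.*

### B. Related works

**1) Protocols for flows and cuts [3]–[10].** The bounds in [4]–[6] combine combinatorial flow algorithms with graph sparsification. Those in [7], [8] simulate interior-point methods, paying $\tilde O(n)$ bits in each of $\tilde O(\sqrt n)$ iterations. Protocols for general linear programs [9], [10] have at least quadratic cost in the dimension. The closest protocol to ours is [3], which also moves a public centroid in response to single arcs. There, every transmitted arc removes part of a convex body. Here, it reweights a density and carries correct information only in expectation.

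**2) Encoding of differences [1], [11], [12].** The form of our compression rule, the shrinking bias, and the input-dependent length come from [1]. That paper quantizes the vectors exchanged by a contractive iteration, at $\Omega(n)$ bits per round in dimension $n$, and does not consider flows. Sampling the difference from a periodically refreshed gradient, and restarting from a random iterate, are ideas from SVRG [11]. Compressed gradient differences appear in DIANA [12]. The linear rates of these methods require smoothness, which the dual of (P) lacks.

**3) Other tools [13]–[17].** We use continuous exponential weights and their relative-entropy analysis [13]. Weighted sampling of constraints goes back to Clarkson [14]. Threshold rounding [16] and cycle canceling [15] are classical.

### C. Organization and notation

Sec. II presents the model, and Sec. III the outer iteration. Sec. IV constructs the quantizer. Sec. V gives the communication bounds, and Sec. VI concludes. Proofs are in the appendices.

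We write $[z]_+=\max\{z,0\}$ and $\mathbb E_\mu g=\int g\,d\mu$. Relative entropy is denoted by $\mathrm{KL}$. An object is *public* if the coordinator and all agents can compute it. The symbol $\tilde O$ hides powers of $\log N$.

## II. A General Model for Flows and Cuts: Exact Communications

### A. Warm-up: The dual of a circulation problem

For potentials $x\in\mathbb R^n$, define
$$F(x)=\sum_{e=(u,v)}c_e\,[x_u-x_v-w_e]_+ .$$
Every feasible $f$ satisfies $F(x)\ge\sum_ef_e(x_u-x_v-w_e)=-w(f)$. Equality holds exactly under *complementary slackness*:

$$
x_u-x_v>w_e\ \Rightarrow\ f_e=c_e,\qquad x_u-x_v<w_e\ \Rightarrow\ f_e=0. \tag{1}
$$

A feasible $f$ is optimal if and only if its residual graph has no negative cycle [15]. In that case, let $-x_v$ be the least cost of a residual path ending at $v$, with the empty path allowed. These potentials satisfy (1), and $\|x\|_\infty\le(n-1)N$.

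Hence $\min F$ is the negative of the optimal value of (P). Moreover, a feasible $f$ and a vector $x$ satisfy (1) if and only if both are optimal.

### B. Proposed general model

More generally, we minimize

$$
F(x)=\sum_e\phi_e(x),\qquad \phi_e(x)=c_e\Big[\max_{u\in T_e}x_u-\min_{v\in H_e}x_v-w_e\Big]_+ , \tag{M}
$$

where $T_e,H_e\subseteq[n]$ are nonempty and each term is known to one agent.

**Assumption 1.** The numbers $c_e\ge1$ and $w_e$ are integers. The integer $N$ bounds $n$, $k$, the number of terms, and all $c_e$ and $|w_e|$. The function $F$ has a minimizer $x^\star$ with $\|x^\star\|_\infty\le N^2-1$.

We fix such an $x^\star$ and set $F^\star=F(x^\star)$. The dual of (P) satisfies Assumption 1 by Sec. II-A. Approximate minimizers can be rounded without loss.

**Lemma 2.** *If $\theta$ is uniform on $[0,1)$, then $\mathbb E\,F(\lfloor y+\theta\mathbf 1\rfloor)=F(y)$ for every $y\in\mathbb R^n$. In particular, $F$ has an integer minimizer and $F^\star$ is an integer.*

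*Proof:* See Appendix A.

Each $\phi_e$ is the maximum of its affine *pieces*, namely $0$ and $c_e(x_u-x_v-w_e)$ for $u\in T_e$, $v\in H_e$. A *prediction* $a=(a_e)$ selects one piece of every term. Its sum and its *prediction error* are
$$A_a=\sum_ea_e,\qquad D_a=F-A_a\ge0 .$$
Each piece $a_e$ stays private. Only the integer vector $\nabla A_a$ is made public.

Given a point $y$, the *updated prediction* $a[y]$ selects in each term a piece that is maximal at $y$. It keeps $a_e$ when $a_e$ is maximal, and otherwise breaks ties by a fixed rule. The *innovation* of term $e$ is the affine function $g_e=a[y]_e-a_e$. From the definitions,

$$
\sum_eg_e(y)=D_a(y),\qquad \sum_e[g_e(x)]_+\le D_a(x)\quad\text{for all }x. \tag{2}
$$

We measure the quality of $y$ by its objective gap plus the error of the updated prediction at the optimum:

$$
G_a(y)=F(y)-F^\star+D_{a[y]}(x^\star)=A_{a[y]}(y)-A_{a[y]}(x^\star). \tag{3}
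$$

*Discussion:* For (P), a prediction declares each arc either empty or full. The number $D_a(x^\star)$ is the total weighted violation of (1). The innovations correspond to the residual arcs that violate (1) at $y$. Publishing a new prediction costs $O(kn\log N)$ bits, so we can afford only a few updates.

## III. A General Model for Flows and Cuts: Quantized Communications

Between two updates, the agents describe $D_a$ coarsely and use the description to agree on a point. We first treat this step as a black box $\mathcal Q$, subject to the following analogue of the rule in [1].

**Definition 3 (BC-rule).** Let $\mathcal Q(a,\eta)$ be a randomized protocol that starts with $\nabla A_a$ public and returns a public point $y$. It satisfies the BC-rule with *bias* $\eta$ and *compression rate* $\omega$ if, for every prediction $a$,

$$
\mathbb E\,G_a(y)\le\eta+\omega\,D_a(x^\star). \tag{4}
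$$

**Algorithm 1 (outer iteration).** Set $a^0_e=0$ for all $e$, $\eta^j=N^32^{-j}$, and $J=\lceil\log_2(16N^3)\rceil$. For $j=0,\dots,J-1$:

- **(S.1)** Compute $y^{j+1}=\mathcal Q(a^j,\eta^j)$ with fresh randomness.
- **(S.2)** Each agent sets $a^{j+1}=a^j[y^{j+1}]$ on its own terms and sends the gradient of their sum. The coordinator broadcasts $\nabla A_{a^{j+1}}$.

Finally, the coordinator draws $\theta$ uniformly from $[0,1)$ and broadcasts $\hat x=\lfloor y^J+\theta\mathbf 1\rfloor$.

### A. Convergence analysis

**Theorem 4.** *Under Assumption 1, suppose that $\mathcal Q$ satisfies the BC-rule with $\omega=1/4$ for every $\eta\in[1/16,N^3]$. Then*
$$\mathbb E\,D_{a^j}(x^\star)\le4\eta^j,\qquad j=0,\dots,J,$$
*and $\hat x$ minimizes $F$ with probability at least $3/4$.*

*Proof:* See Appendix A.

The prediction error and the bias shrink at the same rate. It therefore suffices to build a quantizer whose cost depends on them only through their ratio.

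## IV. One-Term Quantizer With Adaptive Length

### A. Quantizer design

The quantizer maintains a public log-concave density on $\mathcal X=[-N^2,N^2]^n$. In each round, one innovation at the mean of this density is drawn, with probability proportional to its mean absolute value.

Let $\kappa$ be the absolute constant of Lemma 12 in Appendix B, and set
$$\alpha=\frac1{64\kappa},\qquad L=n\ln(24N^4),\qquad \Gamma=\frac{2L}{\eta}.$$

**Algorithm 2 (the quantizer $\mathcal Q(a,\eta)$).** Let $\mu_1$ be uniform on $\mathcal X$. Run the following rounds $r=1,2,\dots$ until the step sizes $\gamma_r$ sum to $\Gamma$.

- **(S.1) Magnitudes.** Let $y_r$ be the mean of $\mu_r$. Define the public quantities
$$g_0=A_a-A_a(y_r),\qquad \rho_0=\mathbb E_{\mu_r}|g_0|.$$
Agent $i$ computes its innovations $g_e$ at $y_r$, the numbers $\rho_e=\mathbb E_{\mu_r}|g_e|$, and their sum $V_i$. It sends the least integer $b_i\ge0$ such that $\hat V_i:=2^{b_i}\eta/k\ge V_i$. The coordinator broadcasts $\sum_i2^{b_i}$. Everyone sets
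$$\hat V=\rho_0+\sum_i\hat V_i,\qquad \gamma_r=\min\Big\{\alpha/\hat V,\ \Gamma-\sum_{r'<r}\gamma_{r'}\Big\}.$$

- **(S.2) One term.** The coordinator selects the index $0$ with probability $\rho_0/\hat V$, and agent $i$ with probability $\hat V_i/\hat V$. A selected agent draws its term $e$ with probability $\rho_e/\hat V_i$, and draws nothing with the remaining probability. The outcome is relayed to everyone, together with $g_e$ if a term was drawn.

- **(S.3) Reweighting.** Define
$$h_0=g_0+\tfrac18[g_0]_+,\qquad h_e=g_e+\tfrac14[g_e]_+\quad(e\ne0).$$
If index $e$ was drawn, including $e=0$, put $\ell_r=\gamma_r\hat Vh_e/\rho_e$. Otherwise put $\ell_r=0$. Set $\mu_{r+1}\propto\exp(-\ell_r)\,\mu_r$.

After the last round $R$, the coordinator draws $\hat r$ with $\Pr(\hat r=r)=\gamma_r/\Gamma$ and announces it. The output is $y_{\hat r}$.

Each $\ell_r$ is public and convex, so every $\mu_r$ is public and log-concave. The real numbers $\rho_e$ and the points $y_r$ are never transmitted.

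**Theorem 5.** *Under Assumption 1, Algorithm 2 satisfies the BC-rule with bias $\eta$ and compression rate $1/4$, for every $\eta\in[1/16,N^3]$.*

*Proof:* See Appendix B.

The two parts of $h_e$ have different roles. The affine part is a noisy gradient step. The positive part is large on average under $\mu_r$ whenever that step is noisy. At $x^\star$, however, the positive parts of all innovations sum to at most $D_a(x^\star)$, by (2). They therefore pay for the sampling noise, at a price proportional to the prediction error.

### B. Adaptive encoding scheme

An innovation is specified by $c_e$, $w_e$, and at most four vertices. A large prediction error leads to small steps, and so to more rounds.

**Lemma 6.** *In the setting of Theorem 5, each round uses $O(k\log N)$ bits, and*
$$\mathbb E\,R\le1+\frac L\alpha\Big(130+32\,\frac{D_a(x^\star)}{\eta}\Big).$$

*Proof:* See Appendix B.

No agent needs to know $D_a(x^\star)$. If it is unusually large in some iteration, that iteration takes longer, and (4) still holds.

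## V. Communication Complexity

**Theorem 7.** *Under Assumption 1, Algorithms 1 and 2 find an integer minimizer of (M) with probability at least $3/4$. They use $O(\log N)$ iterations, each with an expected cost of $O(kn\log^2N)$ bits.*

*Proof:* See Appendix C.

Optimal potentials do not determine the flow on arcs with $x_u-x_v=w_e$. We recover it by splitting each arc into parallel copies with slightly different costs. This increases $\log N$ by only a constant factor.

**Theorem 8.** *There is a zero-error protocol for (P) with expected communication $O(kn\log^3N)$. On termination, the agents hold an optimal integral circulation, each on its own arcs. The optimal value and a vector of optimal integer potentials are public.*

*Proof:* See Appendix C.

### A. Special cases and converse

**Corollary 9 (Flows and cuts).** *Maximum $s$–$t$ flow, minimum $s$–$t$ cut, and minimum-cost maximum flow in directed graphs have zero-error protocols with expected communication $O(kn\log^3N)$. The first two bounds also hold for undirected graphs.*

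A directed hyperedge $(T_e,H_e)$ is *cut* by a vertex set $S$ if $T_e\cap S\ne\emptyset$ and $H_e\not\subseteq S$. Undirected hyperedges have $T_e=H_e$.

**Corollary 10 (Hypergraphs).** *Consider a directed hypergraph with at most $N$ hyperedges, of arbitrary sizes and with positive integer weights at most $N$. A minimum $s$–$t$ cut can be found with probability at least $3/4$ using $O(kn\log^3N)$ bits in expectation.*

**Corollary 11 (Converse).** *Computing the value of a maximum flow with bounded error requires $\Omega(n)$ bits for $k=2$, and $\Omega(kn/\log n)$ bits for every $k\ge2$. This holds for unit capacities and $N=O(kn)$.*

*Proofs:* See Appendix D.

Thus, for $k$ and $N$ polynomial in $n$, the randomized communication complexity of maximum flow and of minimum-cost flow is $\tilde\Theta(kn)$.

## VI. Conclusions

We have shown that exact flow problems can be solved with nearly linear communication per agent. The protocol shares an affine prediction of the dual objective and quantizes its error under a biased compression rule. It is randomized, uses $O(n\log^2N)$ rounds in expectation, and treats the local computation of integrals as free. We leave open a deterministic protocol of the same cost, and the exact power of the logarithm.

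## Appendix A: Convergence of the Outer Iteration

### 1. Proof of Lemma 2

Fix a term, and let $p=\max_{u\in T_e}y_u$ and $q=\min_{v\in H_e}y_v$. The floor function is monotone, so the value of the term at $\lfloor y+\theta\mathbf 1\rfloor$ is $c_e[Z-w_e]_+$, where
$$Z=\lfloor p+\theta\rfloor-\lfloor q+\theta\rfloor .$$
The variable $Z$ has mean $p-q$ and takes values in $\{\lfloor p-q\rfloor,\lceil p-q\rceil\}$. Since $w_e$ is an integer, $z\mapsto[z-w_e]_+$ is affine between consecutive integers. The expected value of the term is therefore $\phi_e(y)$, and summing proves the identity.

Taking $y=x^\star$ shows that some integer point has value $F^\star$. ∎

### 2. Proof of Theorem 4

Initially, $D_{a^0}(x^\star)=F^\star\le F(0)\le N^3=\eta^0$.

Suppose that $\mathbb E\,D_{a^j}(x^\star)\le4\eta^j$ for some $j<J$. Since $\eta^j\in[1/16,N^3]$, we may apply (4) conditionally on $a^j$. This gives
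$$\mathbb E\big[F(y^{j+1})-F^\star+D_{a^{j+1}}(x^\star)\big]\le\eta^j+\tfrac14\cdot4\eta^j=4\eta^{j+1}.$$
Both summands on the left are nonnegative, so the induction continues.

At the last iteration, Lemma 2 yields
$$\mathbb E[F(\hat x)-F^\star]=\mathbb E[F(y^J)-F^\star]\le4\eta^J\le\tfrac14 .$$
The variable $F(\hat x)-F^\star$ is a nonnegative integer. It is therefore zero with probability at least $3/4$. ∎

## Appendix B: Analysis of the Quantizer

### 1. Preliminaries

We use two facts about log-concave distributions [17]. First, their affine images are log-concave. Second, if a real log-concave variable $Y$ satisfies $\Pr(|Y|\le z)=p>1/2$, then
$$\Pr(|Y|>\lambda z)\le p\Big(\frac{1-p}{p}\Big)^{(\lambda+1)/2}\quad\text{for all }\lambda\ge1 .$$

**Lemma 12.** *There is an absolute constant $\kappa$ such that $\mathbb E[Y^2\exp(|Y|/\kappa)]\le\kappa$ for every real log-concave $Y$ with $\mathbb E|Y|=1$.*

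*Proof:* Markov's inequality gives $\Pr(|Y|\le3)\ge2/3$. Hence $\Pr(|Y|>3\lambda)\le2^{-\lambda/2}$ for $\lambda\ge1$. Since $1/10<(\ln2)/6$, the expectation $\mathbb E[Y^2\exp(|Y|/10)]$ is at most an absolute constant $\kappa_0$. Take $\kappa=\max\{10,\kappa_0\}$. ∎

Let $\delta=1/(24N^2)$, and let $\nu$ be uniform on the cube $x^\star+[-\delta,\delta]^n\subset\mathcal X$. Then $\mathrm{KL}(\nu\|\mu_1)=L$. Each $\phi_e$ is $2c_e$-Lipschitz for $\|\cdot\|_\infty$, and $\sum_ec_e\le N^2$. Therefore

$$
F(x)\le F^\star+\tfrac1{12}\quad\text{on the support of }\nu. \tag{5}
$$

Write $D^\star=D_a(x^\star)$. For a given round, omit the index $r$ and define
$$V=\rho_0+\sum_{e\ne0}\rho_e,\qquad \bar h=h_0+\sum_{e\ne0}h_e .$$
The rounding in (S.1) gives

$$
V\le\hat V\le2V+\eta. \tag{6}
$$

Each index $e$, including $0$, is drawn with probability $\rho_e/\hat V$. If $\rho_e=0$, then $g_e$ vanishes identically, because $\mu$ has a positive density on $\mathcal X$. Conditionally on the past, the expected loss is thus the function $\gamma\bar h$.

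**Lemma 13.** *In every round,*
$$\mathbb E_\mu\bar h-\mathbb E_\nu\bar h\ \ge\ G_a(y)+\frac V{16}-\frac{D^\star}4-\frac1{32}.$$

*Proof:* Any affine function $g$ satisfies $\mathbb E_\mu g=g(y)$ and $\mathbb E_\mu[g]_+=\frac12\big(\mathbb E_\mu|g|+g(y)\big)$. Using $g_0(y)=0$ and (2), we get

$$
\mathbb E_\mu\bar h=\frac{\rho_0}{16}+\frac98D_a(y)+\frac18\sum_{e\ne0}\rho_e\ \ge\ \frac98D_a(y)+\frac V{16}. \tag{7}
$$

We now bound the three parts of $\mathbb E_\nu\bar h$.

*Affine part.* We have $g_0+\sum_{e\ne0}g_e=A_{a[y]}-A_a(y)$. Its $\nu$-mean is its value at $x^\star$. By (3) and the identity $A_{a[y]}(y)=F(y)$, this value is $D_a(y)-G_a(y)$.

*Positive parts of the innovations.* By (2) and (5),
$$\sum_{e\ne0}\mathbb E_\nu[g_e]_+\le\mathbb E_\nu D_a=\mathbb E_\nu F-A_a(x^\star)\le D^\star+\tfrac1{12}.$$

*Positive part of $g_0$.* On the support of $\nu$, the inequalities $A_a\le F$, $F(y)\ge F^\star$, and (5) give
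$$g_0(x)\le F(x)-F(y)+D_a(y)\le\tfrac1{12}+D_a(y).$$
The right side is nonnegative, so it also bounds $[g_0(x)]_+$.

Adding the three bounds with weights $1$, $\frac14$, and $\frac18$ gives
$$\mathbb E_\nu\bar h\le\frac98D_a(y)-G_a(y)+\frac{D^\star}4+\frac1{32}.$$
Subtracting this from (7) proves the lemma. ∎

### 2. Proof of Theorem 5

On $\mathcal X$, every piece has absolute value at most $3N^3$. Hence $\hat V$ is bounded by a polynomial in $N$. Every round except possibly the last has $\gamma_r=\alpha/\hat V$, so $R$ is also bounded by a polynomial in $N$. Each round has finitely many outcomes, so all expectations over the protocol's draws below are finite sums.

Let $\Phi_r=\mathrm{KL}(\nu\|\mu_r)\ge0$. The update in (S.3) gives

$$
\Phi_{r+1}-\Phi_r=\mathbb E_\nu\ell_r+\ln\mathbb E_{\mu_r}\exp(-\ell_r). \tag{8}
$$

Suppose that index $e$ is drawn. Under $\mu_r$, the variable $Y=g_e/\rho_e$ is log-concave with $\mathbb E|Y|=1$. Also,
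$$|\ell_r|\le2\gamma_r\hat V|Y|\le2\alpha|Y|\le|Y|/\kappa .$$
Apply $\exp(-z)\le1-z+\frac12z^2\exp|z|$, then Lemma 12, and then $\ln z\le z-1$. The result is

$$
\ln\mathbb E_{\mu_r}\exp(-\ell_r)\le-\mathbb E_{\mu_r}\ell_r+2\kappa(\gamma_r\hat V)^2. \tag{9}
$$

Some index is drawn with probability $V/\hat V$. Otherwise $\Phi$ does not change. The last term of (9) thus contributes, in conditional expectation,
$$2\kappa\gamma_r^2\hat VV\le2\kappa\alpha\gamma_rV=\gamma_rV/32 .$$

The quantities $y_r$, $\gamma_r$, and $V^{(r)}$, the value of $V$ in round $r$, are determined before the draw. Combining (8), (9), and Lemma 13 gives
$$\mathbb E[\Phi_{r+1}-\Phi_r\mid\text{past}]\le-\gamma_r\Big(G_a(y_r)+\frac{V^{(r)}}{32}-\frac{D^\star}4-\frac1{32}\Big).$$

Sum over the rounds, taking $\gamma_r=0$ and $\ell_r=0$ after termination. We have $\sum_r\gamma_r=\Gamma$, $\Phi_1=L=\Gamma\eta/2$, $\Phi_r\ge0$, and $1/32\le\eta/2$. Therefore

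$$
\mathbb E\sum_r\gamma_r\Big(G_a(y_r)+\frac{V^{(r)}}{32}\Big)\le\Gamma\Big(\eta+\frac{D^\star}4\Big). \tag{10}
$$

Dropping the nonnegative terms $V^{(r)}$ and dividing by $\Gamma$ gives $\mathbb E\,G_a(y_{\hat r})\le\eta+D^\star/4$. ∎

### 3. Proof of Lemma 6

Since $G_a\ge0$, inequality (10) also gives
$$\mathbb E\sum_r\gamma_rV^{(r)}\le64L+16LD^\star/\eta .$$
We have $\gamma_r\hat V=\alpha$ in every round except possibly the last. Hence, by (6),
$$\alpha(R-1)\le2\sum_r\gamma_rV^{(r)}+\Gamma\eta=2\sum_r\gamma_rV^{(r)}+2L .$$
Taking expectations proves the bound on $\mathbb E\,R$.

The integers $2^{b_i}$, their sum, and $\hat r$ are all bounded by a polynomial in $N$. An innovation has an $O(\log N)$-bit description. Each channel therefore carries $O(\log N)$ bits per round. ∎

## Appendix C: Communication Cost Analysis

### 1. Proof of Theorem 7

Correctness follows from Theorems 4 and 5.

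By Theorem 4 and Lemma 6, each call to $\mathcal Q$ takes $O(L)=O(n\log N)$ rounds in expectation. Its expected cost is therefore $O(kn\log^2N)$ bits.

The gradients in step (S.2) of Algorithm 1 have integer entries of magnitude at most $N^2$, and so does $\hat x$. Sending them costs $O(kn\log N)$ bits per iteration. There are $J=O(\log N)$ iterations. ∎

### 2. Proof of Theorem 8

We use three standard facts about flows with capacities $c$ and a prescribed divergence $b$, where $\sum_vb_v=0$ [15].

- **(F1)** A feasible flow exists if and only if, for every vertex set $S$, the capacity leaving $S$ is at least $\sum_{v\in S}b_v$.
- **(F2)** If the data are integral and a feasible flow exists, then some minimum-cost flow is integral.
- **(F3)** The difference $d$ of two flows is a sum of flows on simple paths and cycles, each agreeing in sign with $d$ on every arc it uses. The path values sum to $\frac12\|\operatorname{div}d\|_1$.

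Let $\mathrm{OPT}$ be the optimal value of (P). One *attempt* consists of the following four steps.

*Step 1: Two dual problems.* Let $M=4N^4$. Define a *refined instance* by replacing every arc $e$ with $M$ parallel arcs of capacity $c_e$ and costs
$$(nM+1)w_e+l,\qquad l=1,\dots,M .$$
This needs no communication, and the new parameters are polynomial in $N$. Apply Theorem 7 to the duals of both the original and the refined instance, obtaining potentials $x$ and $z$ respectively. With probability at least $1/2$, both are optimal. We assume this in the analysis of Steps 2 and 3.

*Step 2: An almost feasible flow.* The owner of $e=(u,v)$ computes
$$\tilde f_e=\frac{c_e}M\,\big|\{l\in[M]:\ z_u-z_v>(nM+1)w_e+l\}\big| .$$

To analyze $\tilde f$, let $\varphi$ be an optimal circulation of the refined instance, and put $f^\circ_e=\frac1M\sum_l\varphi_{e,l}$. Then $f^\circ$ is feasible for (P).

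It is also optimal. Otherwise its residual graph would contain a simple cycle with at most $n$ arcs and cost at most $-1$. Each arc of this cycle has a copy in the residual graph of $\varphi$. These copies form a cycle of cost at most $-(nM+1)+nM<0$, which contradicts the optimality of $\varphi$.

The pair $(\varphi,z)$ satisfies (1). The copies of an arc have distinct costs, so (1) fixes the flow on all but at most one of them. Hence $|\tilde f_e-f^\circ_e|\le c_e/M$, and

$$
\|\operatorname{div}\tilde f\|_1\le\frac{2N^2}M,\qquad w(\tilde f)\le\mathrm{OPT}+\frac{N^3}M. \tag{11}
$$

*Step 3: Exact completion.* Each agent looks for a cycle, ignoring directions, among its own arcs with nonintegral flow. Two arcs with the same endpoints count as a cycle. It pushes flow around the cycle, in a direction that does not increase the cost, until some arc becomes integral. It repeats this until no such cycle remains.

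These operations preserve the divergence and the capacity constraints. The resulting flow $f'$ therefore still satisfies (11), and each agent has at most $n-1$ nonintegral arcs.

Each agent sends the endpoints, capacities, and costs of its nonintegral arcs. It also sends the divergence of its flow on its other arcs, which is now frozen. Let $E'$ be the set of reported arcs, and let $-b$ be the sum of the reported divergences. The coordinator computes an integral minimum-cost flow on $E'$ with divergence $b$ and returns the values to their owners. If no such flow exists, the attempt fails. This step costs $O(kn\log N)$ bits.

We show that such a flow exists. On $E'$, the flow $f'$ has divergence $b+\xi$, where $\|\xi\|_1\le2N^2/M<1$. Hence, for every $S$, the sum $\sum_{v\in S}b_v$ exceeds the capacity of $E'$ leaving $S$ by less than $1$. Both numbers are integers, so the condition of (F1) holds. Let $f''$ be a feasible flow on $E'$ with divergence $b$.

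Next we bound the cost. Decompose $f''-f'$ on $E'$ by (F3), and add only its paths to $f'$. The result has divergence $b$ and lies between $f'$ and $f''$ on every arc, so it is feasible. The paths have total value at most $N^2/M$, and each costs at most $N^2$ per unit. Together with the frozen arcs, we obtain a circulation of cost at most
$$\mathrm{OPT}+\frac{N^3}M+\frac{N^4}M<\mathrm{OPT}+1 .$$

The coordinator's solution, combined with the frozen arcs, is an integral circulation $f$ of no greater cost. By (F2), $\mathrm{OPT}$ is an integer, so $f$ is optimal.

*Step 4: Verification.* Each agent checks (1) for $(f,x)$ on its own arcs, and reports the result and the cost of its flow. The attempt succeeds if all checks pass, and the coordinator then broadcasts the total cost.

Whenever Step 3 returns a flow, $f$ is a feasible integral circulation, whatever $z$ was. A successful attempt therefore certifies that both $f$ and $x$ are optimal.

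Each attempt succeeds with probability at least $1/2$ and has expected cost $O(kn\log^3N)$. Repeating independent attempts until one succeeds at most doubles this expectation. ∎

## Appendix D: Special Cases

### 1. Proof of Corollary 9

For maximum flow, give all arcs cost $0$. Let agent 1 add a return arc $(t,s)$ of capacity $N^2+1$ and cost $-1$. An optimal circulation is then a maximum flow together with its return.

The return arc is never saturated, so optimal integer potentials satisfy $x_s-x_t\ge1$ by (1). Let $S=\{v:x_v\ge x_s\}$. By (1), every original arc leaving $S$ is full and every original arc entering $S$ is empty. Thus $S$ is a minimum cut.

For minimum-cost maximum flow, keep the original costs and give the return arc cost $-N^2$. Every simple residual $s$–$t$ path costs less than $N^2$. An optimal circulation therefore carries a maximum flow, and has least cost among those that do.

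An undirected edge is replaced by two opposite arcs. In each case the parameters remain polynomial in $N$, and Theorem 8 applies. ∎

### 2. Proof of Corollary 10

Take one term of (M) for each hyperedge, with $w_e=0$. Add the term $(N^2+1)[x_t-x_s+1]_+$. For every set $S$ with $s\in S$ and $t\notin S$, the value $F(\mathbf 1_S)$ is the weight of the cut, which is at most $N^2$.

Now let $x$ be an integer vector. If $x_s\le x_t$, then $F(x)>N^2$. If $x_s>x_t$, every hyperedge cut by $\{v:x_v\ge x_s\}$ contributes at least its weight to $F(x)$.

By Lemma 2, $\min F$ is therefore the minimum cut weight. It is attained at an indicator vector, and every integer minimizer yields a minimum cut. Assumption 1 holds with $N^2+1$ in place of $N$, so Theorem 7 applies. ∎

### 3. Proof of Corollary 11

In set disjointness, agent $i$ holds $X_i\subseteq[n]$, and the agents must decide whether $\bigcap_iX_i=\emptyset$. With bounded error, this requires $\Omega(n)$ bits for two agents [18]. It requires $\Omega(kn)$ bits in the coordinator model when $k\ge C\log n$, for a constant $C$ [19].

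Use the vertex set $[n]\cup\{s,t\}$. Agent $i$ holds a unit arc $(s,v)$ for each $v\notin X_i$. Agent 1 also holds a unit arc $(v,t)$ for every $v\in[n]$. The maximum flow has value $n-|\bigcap_iX_i|$, so this value decides disjointness.

For $k<C\log n$, give all but two agents the full set $[n]$. The two-agent bound then gives $\Omega(n)=\Omega(kn/\log n)$. ∎
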